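\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\St}{\mathcal{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Simon's volume problem for homogeneous knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ and $K'$ be homogeneous knots, for instance alternating or positive knots. We prove that if the group of $K$ maps onto the group of $K'$, then the volume of $K$ is at least the volume of $K'$. The epimorphism is arbitrary. In particular it may have degree zero, in which case the functoriality of simplicial volume gives no information.

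The proof expresses volume as $L^2$-torsion. It rests on a comparison theorem for Fuglede--Kadison determinants of Fox matrices along homomorphisms to free groups. We do not settle the problem for arbitrary knots.
\end{abstract}

\maketitle

\section{Introduction}

Given a knot $K$ in $S^3$, we denote by $G_K$ its group and by $\vol(K)$ the total volume of the hyperbolic pieces of its exterior. An epimorphism $G_K\twoheadrightarrow G_{K'}$ should make $K$ the more complicated of the two knots, and Simon proposed several precise forms of this principle \cite[Problem 1.12]{Kir}. Agol and Liu \cite{AL} proved that only finitely many groups $G_{K'}$ occur for a given $K$. Recently S\'anchez-Peralta \cite{SP}, building on work of Friedl and L\"uck \cite{FL}, proved the genus inequality $g(K)\geq g(K')$. Its geometric counterpart (cf.\ \cite{SW1,AL}) is still open.

\begin{prob}\label{prob}
If $G_K$ maps onto $G_{K'}$, must $\vol(K)\geq\vol(K')$?
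\end{prob}

The answer is positive if the epimorphism is induced by a proper map of non-zero degree \cite{Gro}, and this covers the case where $K$ is a two-bridge knot \cite{BBRW}. However, many epimorphisms have degree zero; see \cite{SW2,Kit}. For these, Agol and Liu bound $\vol(K')$ by $\pi$ times the presentation length of $G_K$, which does not give the sharp inequality. Agol and Ren \cite{AR} proved the analogous inequality for ribbon concordances of fibered knots, a setting in which the fundamental class survives.

A knot is \emph{homogeneous} if it has a diagram in whose Seifert graph any two edges on a common cycle come from crossings of the same sign \cite{Crom}. Alternating knots and positive knots are homogeneous. Our main result is the following.

\begin{thm}\label{thm:main}
Let each of $K$ and $K'$ be a homogeneous or a fibered knot. If there is an epimorphism $G_K\twoheadrightarrow G_{K'}$, then $\vol(K)\geq\vol(K')$.
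\end{thm}

The property of these knots that we use is a sign condition. Let $\langle t,E\mid C\rangle$ be a finite presentation of a group $G$ with $|E|=|C|$, and let $\phi\colon G\to\Z$ satisfy $\phi(t)=1$. Let $A=\partial C/\partial E$ be the square Fox matrix. Apply $g\mapsto\tau^{\phi(g)}$ to $A$ and expand the determinant without cancelling anything. We get one \emph{term} $\pm\tau^a$ for each way of choosing a letter in every relator so that every generator in $E$ is chosen once.

\begin{defn}
The presentation is \emph{strong} for $\phi$ if there is at least one term and all terms of highest degree have the same sign. A knot $K$ is \emph{strong} if, for each of the two epimorphisms $G_K\to\Z$, it has a strong presentation whose terms of lowest degree have non-zero sum.
\end{defn}

The name is borrowed from strong Heegaard diagrams \cite{GL}. Homogeneous knots and fibered knots are strong (Proposition~\ref{prop:homog}). For a knot group, the Fuglede--Kadison determinant of $A$ is $\exp(\vol(K)/6\pi)$. So Theorem~\ref{thm:main} is a special case of the next result, whose source need not be a $3$-manifold group.

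\begin{thm}\label{thm:general}
Let $K'$ be a strong knot, $G$ a locally indicable group and $\mu\colon G\to G_{K'}$ an epimorphism. Let $\phi$ be the composition of $\mu$ with an epimorphism $G_{K'}\to\Z$. If $A$ is the Fox matrix of a presentation of $G$ that is strong for $\phi$, then
\[
\vol(K')\leq 6\pi\log\det A .
\]
\end{thm}

We comment on the proof. The genus inequality in \cite{SP} comes from the fact that ranks over the group algebra can only drop under specialization. Determinants do not behave in this way. Abelianization turns $\det A$ into the Mahler measure of the Alexander polynomial, which is unbounded on twist knots although their volumes are bounded.

Our substitute is that the Fox matrix of a family of words in a free group records paths in a tree, so its finite minors are $0$ or $\pm1$. Since non-zero integer polynomials have Mahler measure at least $1$, twisting such a matrix can only increase a suitable determinant. An interpolation argument, in the spirit of \cite{GT}, turns this into a monotonicity theorem for free groups (Theorem~\ref{thm:erase}).

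For knots that are not fibered, two more steps are needed. On the target side, we cut twice along cohomology classes and obtain a free subgroup that carries almost all of the determinant. On the source side, we connect this free group to $G$ through an infinite sequence of free groups, unwinding the kernel a few loops at a time (Theorem~\ref{thm:compare}). The sign condition ensures that the relators of $G$ can be respected at every step, after deleting a negligible proportion of them. The way we simplify the relators is modelled on the Magnus hierarchy of one-relator groups and on the faces of Juh\'asz's sutured Floer polytope \cite{Juh}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects what we need on determinants, Fox matrices and locally indicable groups. Section~\ref{sec:free} proves the two theorems on determinants over free groups. In Section~\ref{sec:vol} we deduce Theorems~\ref{thm:general} and~\ref{thm:main}.

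\section{Preliminaries}\label{sec:prelim}

\subsection{Fuglede--Kadison determinants}
Let $H$ be a group. The trace $\tr M$ of a square matrix over $\C[H]$ is the sum of the coefficients of $1$ in its diagonal entries. It extends to the group von Neumann algebra. For any matrix $A$ over $\C[H]$ put
\[
L(A):=\inf_{\delta>0}\tr\log(AA^*+\delta I)\in[-\infty,\infty).
\]
For square $A$ the \emph{Fuglede--Kadison determinant} is $\det A=e^{L(A)/2}$. In general $L(A)=\log\det(AA^*)$.

We use the standard properties freely \cite{FK,Luck}. The determinant is multiplicative, monotone on positive matrices, and unchanged when $H$ is enlarged. On a block triangular matrix it is the product of the determinants of the diagonal blocks. Moreover $\det(I+AA^*)=\det(I+A^*A)$, and $\det(1-h)=1$ if $h$ has infinite order. Schur complements give \emph{Fischer's inequality}: if the rows of $A$ are distributed among $A'$ and $A''$, then $L(A)\leq L(A')+L(A'')$. A single row of $\ell^1$-norm at most $\ell$ has $L\leq2\log\ell$.

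\begin{thm}[{\cite{LS}, \cite[Theorems 4.3 and 4.9]{Luck}}]\label{thm:LS}
Let $K$ be a non-trivial knot and let $\langle t,E\mid C\rangle$ be a presentation of $G_K$ with $|E|=|C|$ and $t\neq1$. Then $\log\det(\partial C/\partial E)=\vol(K)/6\pi$.
\end{thm}

\subsection{Fox matrices}
A \emph{labelling} of a graph $\Gamma$ assigns an element of a group to each oriented edge, and hence to each edge path. A letter $e^{\pm1}$ of a path $p$ is an \emph{occurrence} $o$ of the edge $e$, with sign $\varepsilon(o)=\pm1$. Let $p_o$ be the initial segment of $p$ that ends at the initial vertex of this copy of $e$. Thus $p_o$ includes the letter exactly when $\varepsilon(o)=-1$.

Let $T$ be a finite family of paths and $E$ a set of edges. The $(p,e)$ entry of the \emph{Fox matrix} $J=\partial T/\partial E$ is the sum, over the occurrences $o$ of $e$ in $p$, of $\varepsilon(o)$ times the label of $p_o$.

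The \emph{incidence graph} $\I(T,E)$ is the bipartite multigraph with a \emph{node} for each element of $T\sqcup E$ and a \emph{link} for each occurrence. Crossing the link $o$ from $p$ to $e$ we read $p_o$, and in the other direction we read its inverse. So a walk $w$ in $\I(T,E)$ \emph{reads} a path in $\Gamma$. Let $\varepsilon(w)$ be the product of the signs of its links. Then
\begin{equation}\label{eq:moments}
\tr (JJ^*)^j=\sum_w\varepsilon(w),
\end{equation}
where $w$ runs over the closed walks of length $2j$ that start in $T$ and read a path with label $1$. If all valences of $\I(T,E)$ are at most $\ell$, then $\|J\|\leq\ell$.

A finite connected graph $\Lambda$ has a labelling in $\pi_1\Lambda$, obtained by collapsing a spanning tree. With this labelling, and with $E$ the set of all edges, define
\[
\Psi(\Lambda,T):=\log\det(I+JJ^*).
\]
This depends only on the homotopy classes of the paths. By \eqref{eq:moments} it is unchanged when $\Lambda$ is enlarged, and it is multiplied by $d$ when we lift everything to a cover of degree $d$. If $\Lambda$ is the rose on a set $S$, then $T$ is a family of elements of the free group $F(S)$ and we write $\Psi_S(T)$.

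\begin{lem}\label{lem:add}
If $w$ is a word of length at most $\ell$ in $S\cup T$, then
\[
\Psi_S(T)\leq\Psi_S(T\cup\{w\})\leq\Psi_S(T)+\log(1+\ell^2).
\]
\end{lem}
\begin{proof}
Let $M=\binom{I}{J}$, so that $\Psi_S(T)=\log\det(M^*M)$. By the chain rule the new row is $aM$ with $\|a\|\leq\ell$. Adding it multiplies the determinant by $\det(1+a\Pi a^*)$, where $\Pi=M(M^*M)^{-1}M^*$ is a projection.
\end{proof}

\subsection{Strong graphs and stacks}
A bipartite multigraph $B$ with signed links has an integer matrix. The terms of its ordinary determinant correspond to the perfect matchings of $B$. We call $B$ \emph{nonsingular} if this matrix is invertible over $\Q$. We call $B$ \emph{strong} if it has a perfect matching and all terms have the same sign. In that case $B$ is nonsingular, and the number of perfect matchings is the absolute value of the determinant.

Suppose that $B$ is strong, that a subgraph $B'$ has a perfect matching, and that the nodes outside $B'$ can be matched among themselves. Then $B'$ is strong. This applies to connected components, and to spanning subgraphs that have a perfect matching.

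Now let $B$ have a perfect matching and integer weights $a(o)$ on its links. By Egerv\'ary's theorem \cite{Sch} there is an integer function $h$ on the nodes such that $h(e)+a(o)\leq h(c)$ for each link $o$ between a row $c$ and a column $e$, and such that the links with equality contain a perfect matching. These links form a spanning subgraph, the \emph{top face}. Its perfect matchings are the perfect matchings of $B$ of maximal weight. Reversing the inequalities gives the \emph{bottom face}. Thus a presentation is strong for $\phi$ exactly when the top face of $\I(C,E)$, for the weights $\phi(c_o)$, is strong.

\begin{defn}
A \emph{stack} on a finite connected graph consists of a finite family of closed paths, called \emph{cells} and partitioned into $C_1,\dots,C_u$, and of disjoint sets of edges $E_1,\dots,E_u$. We require that each \emph{block} $\I(C_i,E_i)$ is connected and strong, and that no edge of $E_j$ occurs in a cell of $C_i$ when $j>i$. The edges in no $E_i$ are \emph{free}.
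\end{defn}

We identify a presentation with its $2$-complex, so it makes sense for a presentation to be a stack.

\subsection{Locally indicable groups}
A group is \emph{locally indicable} if every non-trivial finitely generated subgroup maps onto $\Z$. This class contains the knot groups \cite{HS} and is closed under extensions and free products. Every element of a locally indicable group acquires a root of any given order in some locally indicable overgroup \cite{How2}. We also need Howie's theorem on equations.

\begin{thm}[\cite{How1}]\label{thm:Howie}
Let $Z$ be a subpresentation of $Z'$ with $H_2(Z',Z;\Q)=0$. If $\pi_1Z$ is locally indicable, then $\pi_1Z\to\pi_1Z'$ is injective.
\end{thm}

\section{Determinants over free groups}\label{sec:free}

\subsection{Erasing loops}

\begin{thm}\label{thm:erase}
Let $T$ be a finite family of paths in a finite connected graph $\Lambda$, and let $D$ be a set of loop edges. Let $\overline T$ be obtained from $T$ by erasing all letters in $D$. Then $\Psi(\Lambda\smallsetminus D,\overline T)\leq\Psi(\Lambda,T)$.
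\end{thm}
\begin{proof}
Let $\ell\geq1$ bound the total number of letters in $T$. It also bounds the valences of the incidence graph in every cover. Fix $\eta>0$ and a non-constant polynomial $P$ such that $g(x)=P(x)-\log(1+x)$ satisfies $g(0)=0$ and $\int_0^{\ell^2}|g'|\leq\eta$. Call a walk \emph{short} if its length is at most $2\deg P$. It then reads a path of length at most $\rho:=2\ell\deg P$.

Consider pairs $(\Lambda_1,D_1)$, where $\Lambda_1$ is a connected cover of $\Lambda$ of finite degree $d$ and $D_1$ is a set of loop edges lying over $D$. Label $\Lambda_1$ in $\pi_1(\Lambda_1\smallsetminus D_1)$, giving the label $1$ to the loops of $D_1$. Let $J_1$ be the Fox matrix of the lifts of $T$ with respect to the edges that do not lie over $D$. Put
\[
\Phi(\Lambda_1,D_1):=\tfrac1d\tr P(J_1J_1^*).
\]
Then $\Phi(\Lambda,D)\geq\Psi(\Lambda\smallsetminus D,\overline T)-\eta|T|$. Since deleting columns does not increase $\Psi$, we also have $\Phi(\Lambda_1,\emptyset)=\Phi(\Lambda,\emptyset)\leq\Psi(\Lambda,T)+\eta|T|$.

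We describe one step of an interpolation. Neither $\Phi$ nor $|D_1|/d$ changes if we pass to a finite cover of $\Lambda_1\smallsetminus D_1$ and lift $D_1$ to loops. So assume that $\Lambda_1\smallsetminus D_1$ has girth greater than $4\rho+1$. Then every short closed walk reads a path with label $1$. Choose $D'\subseteq D_1$ with pairwise distances greater than $\rho$ and $|D'|\geq\kappa|D_1|$, where $\kappa>0$ depends only on $\Lambda$ and $\rho$.

The path read by a short closed walk meets at most one loop $z\in D'$. If it meets $z$, then its label for $(\Lambda_1,D_1\smallsetminus D')$ is $1$ exactly when the exponent sum of $z$ is zero. For $z\in D'$ and $|\chi|=1$, let $M_\chi$ be the complex Fox matrix of the lifts of $T$ that start within distance $\rho$ of $z$. Here we label $z$ by $\chi$ and all other edges by $1$, and again omit the columns over $D$. By \eqref{eq:moments},
\[
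d\bigl(\Phi(\Lambda_1,D_1\smallsetminus D')-\Phi(\Lambda_1,D_1)\bigr)=\sum_{z\in D'}\delta_z,
\]
where
\[
\delta_z=\int\bigl(\Tr P(M_\chi M_\chi^*)-\Tr P(M_1M_1^*)\bigr)\,d\chi ,
\]
$\Tr$ is the ordinary trace and $d\chi$ is the Haar probability measure on the circle.

\begin{claim}
We have $\delta_z\geq-\ell\eta$.
\end{claim}
\begin{proof}
The rows of $M_1$ are signed incidence vectors of paths in a tree, with some columns deleted. By Tutte's theorem on network matrices \cite[Section 19.3]{Sch}, every minor of $M_1$ is $0$ or $\pm1$. By the Cauchy--Binet formula, $\det(I+M_\chi M_\chi^*)$ is the sum of the squared moduli of all minors of $M_\chi$, including the empty one. Hence $N=\det(I+M_1M_1^*)$ is the number of minors that do not vanish at $\chi=1$.

These minors $f_1,\dots,f_N$ are non-zero integer Laurent polynomials in $\chi$, so $\int\log|f_i|\,d\chi\geq0$. The inequality of arithmetic and geometric means gives
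\[
\int\log\det(I+M_\chi M_\chi^*)\,d\chi\geq\log N+\frac2N\sum_i\int\log|f_i|\,d\chi\geq\log N .
\]
The matrices $M_\chi$ and $M_1$ differ in at most $\ell$ rows. By interlacing, the eigenvalue counting functions of $M_\chi M_\chi^*$ and $M_1M_1^*$ differ by at most $\ell$. So $|\Tr g(M_\chi M_\chi^*)-\Tr g(M_1M_1^*)|\leq\ell\eta$, and the claim follows.
\renewcommand\qedsymbol{$\diamond$}
\end{proof}

Start with $(\Lambda,D)$ and repeat this step. The ratio $|D_1|/d$ tends to zero, and $\Phi$ drops in total by at most $\ell\eta|D|$. Only $O(|D_1|)$ short closed walks read a path that meets $D_1$, so $\Phi(\Lambda_1,D_1)$ tends to $\Phi(\Lambda,\emptyset)$. Thus $\Phi(\Lambda,\emptyset)\geq\Phi(\Lambda,D)-\ell\eta|D|$. Now let $\eta\to0$.
\end{proof}

\subsection{Homomorphisms from stacks}
The rest of this section proves the following comparison theorem.

\begin{thm}\label{thm:compare}
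Let $Z=\langle E\mid C\rangle$ be a stack with free generators $E_0$, and let $\ell\geq1$ bound the valences of $\I(C,E)$. Let $\nu\colon\pi_1Z\to F(S)$ and $\lambda\colon\pi_1Z\to H$ be homomorphisms, with $S$ finite and $H$ locally indicable. Let $P$ be a real polynomial with $P\geq\log$ on $(0,\ell^2]$.

Let $C^\circ\subseteq C$ have the following property: if a closed walk of length at most $2\deg P$ in $\I(C^\circ,E)$ reads a word killed by $\lambda$, then this word is trivial in $\pi_1Z$. Put $A^\circ=\lambda(\partial C^\circ/\partial E)$. Then
\[
\Psi_S(\nu E)\leq\Psi_S(\nu E_0)+\tr P(A^\circ A^{\circ*})+|E_0|\log16+2|C\smallsetminus C^\circ|\log\ell .
\]
\end{thm}

No relation between $\nu$ and $\lambda$ is assumed. The proof passes through objects of the following kind.

\begin{defn}
A \emph{state} $\St$ is a stack on a graph $\Gamma$ together with a map $r$, as follows. The free edges are the edges of a connected spanning subgraph $\Lambda$ together with a set $D$ of loops. The map $r$ sends each edge of $\Gamma$ to a path in $\Lambda$ with the same endpoints. It is the identity on $\Lambda$, and it sends all cells and all loops of $D$ to null-homotopic paths. We put
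\[
\Psi(\St):=\Psi\bigl(\Lambda,(r(e))_{e\notin\Lambda}\bigr).
\]
A connected subgraph of the incidence graph is \emph{flat} if $r$ sends the path read by each of its closed walks to a null-homotopic path. The state is \emph{flat} if all of its blocks are.
\end{defn}

Through $r$, every cover of $\Lambda$ induces a cover of $\Gamma$. All cells and all loops of $D$ lift to closed paths in it, and a flat block lifts to disjoint copies of itself.

To \emph{anchor} an edge $e\notin\Lambda$ that lies in no block, we add to $D$ a new loop $k$ at the initial vertex of $e$, and we add the \emph{anchor cell} $e^{-1}k\,r(e)$. This cell and $e$ form a block with one link, which we put first in the stack. A block with one link is always flat.

\begin{lem}[Flattening]\label{lem:flat}
Let $\St$ be a state and $\delta>0$. There is a cover of some finite degree $d$ that becomes a flat state $\St'$ after deleting some cells and anchoring equally many edges. Moreover:
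\begin{enumerate}[label=(\roman*)]
\item the new anchor cells have total length at most $\delta d$, and $\Psi(\St')=d\,\Psi(\St)$;
\item the flat blocks of $\St$ are lifted to disjoint copies of themselves;
\item every other block of $\St'$ is a new anchor, or lies over a non-flat block of $\St$ and has fewer links than that block.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Q=\pi_1\Lambda$. We prove the following statement for each connected strong graph $B$ mapped to $\Lambda$ and each $\delta>0$, by induction on the number of links.

\emph{There is a finite-index subgroup $N_B\leq Q$ with this property. In the cover $\widetilde B$ induced by any normal subgroup $N\leq N_B$ of finite index $d$, one can discard at most $\delta d$ cells and equally many edges so that the remaining nodes span a sequence of flat strong blocks in stack order. These blocks have fewer links than $B$, unless $B$ is flat.}

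This suffices. We apply it to all blocks with a common $N$ and anchor the discarded edges. The lengths of the anchor cells are bounded independently of $\delta$.

If $B$ is flat there is nothing to do. Otherwise the image $R$ of $\pi_1B$ in $Q$ is a non-trivial finitely generated free group, so there is an epimorphism $\psi\colon R\to\Z$. Represent its pullback to $B$ by integer weights $a(o)$. Take the top face $B^+$, with its function $h$, and consider the \emph{slack} $h(c)-h(e)-a(o)\geq0$ of each link. Let $b$ be the largest slack. We have $b>0$ because $\psi\neq0$. So the components of $B^+$ are strong and have fewer links than $B$.

Fix $m>b$. By M.~Hall's theorem \cite{Hall} we can choose $N_B$ normal with $N_B\cap R\leq\psi^{-1}(m\Z)$. We also take it inside the subgroups that induction provides for the components of $B^+$. Then the nodes of $\widetilde B$ have heights in $\Z/m$ such that, along each link, the height of the cell exceeds that of the edge by the slack. Represent heights in $\{0,\dots,m-1\}$. After adding a constant, at most a proportion $b/m$ of the cells have height less than $b$.

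Apply the inductive statement to the preimage of $B^+$. Each resulting block has constant height, and we discard those of height less than $b$. A remaining cell is linked only to edges of the same or smaller height, and the links at equal height lie over $B^+$. So we may order the remaining blocks first by height and then by their inductive order. It remains to take $m$ large and the inductive parameter small.
\end{proof}

The \emph{cone} $U(k)$ of a loop $k\in D$ is the smallest union of blocks that contains every cell in which $k$ or an edge of $U(k)$ occurs. A flat state is \emph{prepared} if, for every $k\in D$, the subgraph of the incidence graph spanned by $k$ and $U(k)$ is flat.

Every flat state has a prepared finite cover. Indeed, in the cover induced by the universal cover of $\Lambda$ the blocks are finite and chains of blocks have bounded length. Hence all cones there are finite. By residual finiteness they embed in some finite cover.

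\begin{lem}[Releasing loops]\label{lem:release}
Let $\St$ be a prepared state and let $D'\subseteq D$ consist of loops with pairwise disjoint cones. Then there is a state $\St^+$ with $\Psi(\St^+)\geq\Psi(\St)$, obtained by changing $r$ and doing the following for each $k\in D'$. We add to $\Lambda$ a loop $z_k$ at the vertex of $k$, and we remove $k$ from $D$. We add a \emph{root cell} $k^{-1}z_k^{\,q}$, for some $q\geq1$ depending on $k$. This cell and $k$ form a new first block.
\end{lem}
\begin{proof}
Fix $k\in D'$. We look for integers $n(e)$, supported on $k$ and the edges of $U(k)$, with $q:=n(k)>0$ and
\[
\sum_{o}\varepsilon(o)\,n(e_o)=0\qquad\text{for each cell $c$}.
\]
Here $o$ runs over the occurrences in $c$, and $e_o$ is the edge that occurs. The equations for cells outside $U(k)$ are trivial. The others form a block triangular system whose diagonal blocks are strong, hence nonsingular. So there is a rational solution with $n(k)=1$, and we clear denominators.

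Let $x$ be $k$ or a node of $U(k)$. Take any walk from $x$ to $k$ in the subgraph that these nodes span, and let $g_x$ be the image under $r$ of the path it reads. Since $\St$ is prepared, $g_x$ is well defined up to homotopy, and $g_c\simeq r(c_o)g_{e_o}$. For the edges among these nodes put
\[
r^+(e):=g_e\,z_k^{\,n(e)}g_e^{-1}\,r(e).
\]
Do this for all $k\in D'$, and leave $r$ unchanged on the other edges. As the cones are disjoint, a cell $c$ of $U(k)$ is affected only by $k$, and
\[
r^+(c)\simeq g_c\,z_k^{\,\sum_o\varepsilon(o)n(e_o)}g_c^{-1}\,r(c)\simeq1 .
\]
Also $r^+(k)\simeq z_k^{\,q}$. So we have a state. Erasing the loops $z_k$ from $r^+$ recovers $r$, and Theorem~\ref{thm:erase} gives the inequality.
\end{proof}

\begin{lem}\label{lem:state}
Let $\St$ be a flat state.
\begin{enumerate}[label=(\roman*)]
\item Let $M$ be the Fox matrix of all cells with respect to all edges, labelled in $\pi_1\Lambda$ through $r$. Then $\Psi(\St)\leq L(M)$.
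\item Let $\lambda$ be a labelling of $\Gamma$ in a locally indicable group that kills all cells. Let $\gamma$ be a closed path, none of whose edges lies in $D$ or in a cone. If $r(\gamma)$ is null-homotopic, then $\lambda(\gamma)=1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Write $M=(M_1,M_\Lambda,M_D)$ according to the non-free edges, the edges of $\Lambda$ and the loops of $D$. Let $J$ be the Fox matrix of the paths $r(e)$ with $e$ non-free. The chain rule gives $M_1J+M_\Lambda=0$, so $MM^*\geq M_1(I+JJ^*)M_1^*$. The square matrix $M_1$ is block triangular. By flatness, each diagonal block becomes a nonsingular integer matrix after multiplying its rows and columns by group elements. Hence $\det M_1\geq1$.

(ii) The path $\gamma$ lifts to a closed path in the cover induced by the universal cover of $\Lambda$. Let $W$ be the smallest subcomplex that contains this lift and contains the whole block of each of its non-free edges. It is finite and connected, and it contains no lift of a loop of $D$. So its vertices and free edges form a forest $W_0$. The blocks are nonsingular, so $H_1(W,W_0;\Q)=0$, and hence $H_1(W;\Q)=0$. Thus $\lambda(\pi_1W)$ is a finitely generated locally indicable group with finite abelianization. It is therefore trivial.
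\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Take the rose on $S\sqcup E$ with the cells $C$. Let $\Lambda$ be the rose on $S$, let $r(e)=\nu(e)$, and anchor all edges of $E_0$. This gives a state $\St_0$ with $\Psi(\St_0)=\Psi_S(\nu E)$.

Flatten and prepare $\St_0$ to obtain $\St_1$. Given $\St_i$, release a largest set $D_i'\subseteq D_i$ of loops with pairwise disjoint cones, and then flatten and prepare to obtain $\St_{i+1}$. Let $d_i$ be the product of the degrees of the covers taken up to stage $i$. By Lemmas~\ref{lem:flat} and~\ref{lem:release},
\begin{equation}\label{eq:mono}
\Psi_S(\nu E)\leq\Psi(\St_i)/d_i\qquad\text{for all }i.
\end{equation}

Give each edge and cell of $\St_i$ the \emph{mass} $1/d_i$. Fix $\epsilon>0$. We choose the flattenings so that their anchor cells, counted with mass, have total length at most $\epsilon$. Then the deleted cells have total mass at most $\epsilon$. The loops that are ever put into $D$ have total mass at most $|E_0|+\epsilon$.

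We extend $\lambda$ to a labelling of each $\St_i$ that kills all cells. It is trivial on $S$ and is pulled back to covers. On a new loop of $D$ it is determined by the anchor cell. On a loop $z_k$ it is a $q$th root of $\lambda(k)$ in a locally indicable overgroup.

A \emph{thread} is a sequence $x=(x_i)$ in which $x_{i+1}$ is a lift of $x_i$. It starts at the stage where $x_i$ is created, and it consists either of cells that are never deleted or of edges outside $\Lambda$. The masses define a measure on the edge threads. Links between threads are compatible sequences of links, and following a walk preserves the measure.

Along a thread, the number of links in the block of $x_i$ never increases, and it drops whenever that block has to be flattened. So from some stage on this block is lifted isomorphically. Hence the threads are partitioned into finite \emph{limit blocks} and \emph{permanent loops}, the latter being the threads that stay in $D$ forever.

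Regard each permanent loop as a limit block with one edge and no cells. For distinct limit blocks write $B\to B'$ if an edge of $B$ occurs in a cell of $B'$. An edge outside $\Lambda$ has at most $\ell+2$ occurrences, so this directed graph is locally finite.

\begin{claim}\label{claim:finite}
Each limit block has finitely many ancestors and finitely many descendants.
\end{claim}
\begin{proof}
Otherwise K\"onig's lemma gives an infinite sequence $B^1,B^2,\dots$ of distinct limit blocks joined by arrows that all point in the same direction. Permanent loops and root blocks receive no arrows, and anchors receive arrows only from these. After dropping two terms, we may therefore assume that the cells of all $B^j$ lie over $C$.

Let $B^j_i$ be the block of $\St_i$ under $B^j$. Its position in the stack is monotone in $j$, so $B^j_i$ equals a fixed block $B_i$ for all large $j$. The block $B_{i+1}$ lies over $B_i$, so the number of links of $B_i$ is constant from some stage $i_1$ on. By Lemma~\ref{lem:flat}, for $i\geq i_1$ the preimage of $B_i$ in $\St_{i+1}$ is a disjoint union of blocks that are copies of $B_i$.

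Choose $j_1$ such that $B^j_{i_1}=B_{i_1}$ for all $j\geq j_1$. A link inside $B_i$ lifts to a link inside one of its copies. By induction on $i$, we get $B^j_i=B_i$ for all $i\geq i_1$ and $j\geq j_1$. So the link that joins $B^j$ to $B^{j+1}$ lies inside one block at every late stage. Hence $B^j=B^{j+1}$, a contradiction.
\renewcommand\qedsymbol{$\diamond$}
\end{proof}

Any finite set of threads has stable blocks and stable links from some stage on. So for large $i$, the blocks of $\St_i$ that can be reached from a given $x_i$, in either direction, are the images of the corresponding limit blocks.

\begin{claim}\label{claim:cones}
The mass of the edges of $\St_i$ that lie over $E$ and belong to a cone tends to $0$.
\end{claim}
\begin{proof}
For $k\in D_i$ let $\deg_i(k)$ be the number of other loops of $D_i$ whose cones meet $U(k)$. The Caro--Wei bound for independent sets \cite{AS} gives
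\[
|D'_i|\geq\sum_{k\in D_i}\frac1{1+\deg_i(k)} .
\]
Each thread is released at most once, so $\sum_i|D_i'|/d_i\leq|E_0|+\epsilon$. Hence $\sum_i(1+\deg_i(k_i))^{-1}$ is finite for almost every permanent loop $(k_i)$. But by Claim~\ref{claim:finite} the numbers $\deg_i(k_i)$ are bounded along every permanent loop. So the permanent loops form a null set.

The ancestors of a thread are reached from it by countably many measure-preserving partial maps. Therefore almost every thread $x$ over $E$ has no permanent loop among its ancestors. For such $x$, Claim~\ref{claim:finite} shows that $x_i$ lies in no cone when $i$ is large. Dominated convergence finishes the proof.
\renewcommand\qedsymbol{$\diamond$}
\end{proof}

Now apply Lemma~\ref{lem:state}(i) to $\St_i$ and split the rows by Fischer's inequality. After division by $d_i$, the pieces contribute as follows.
\begin{itemize}
\item The lifts of $C\smallsetminus C^\circ$ contribute at most $2|C\smallsetminus C^\circ|\log\ell$.
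\item The anchors created by flattening contribute at most $2\epsilon$.
\item The lifts of the anchors of $\St_0$ have Gram matrix $2I+JJ^*$, up to unitary conjugation. Here $J$ is the Fox matrix of the lifts of the paths $\nu(e)$, $e\in E_0$. These paths lie in a subgraph of $\Lambda$ that covers the rose on $S$ with degree $d_i$. So the contribution is at most $|E_0|\log2+\Psi_S(\nu E_0)$.
\item In the same way, the lifts of one root cell contribute its mass times
\[
\int\log\bigl(1+|1+\chi+\dots+\chi^{q-1}|^2\bigr)d\chi=\int\log\bigl(|1-\chi|^2+|1-\chi^q|^2\bigr)d\chi\leq\log8 .
\]
In total the root cells contribute at most $(|E_0|+\epsilon)\log8$.
\item The surviving lifts of $C^\circ$, with Fox matrix $A_i^\circ$, contribute at most $d_i^{-1}\tr P(A^\circ_iA_i^{\circ*})$.
\end{itemize}

We compute the last quantity with \eqref{eq:moments}. Let $w$ be a closed walk of length at most $2\deg P$ in $\I(C^\circ,E)$, reading the word $\gamma$. Let $\theta_i(w)$ be the proportion of its $d_i$ lifts that use only surviving cells, are closed, and read a path killed by $r$.

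If $\lambda(\gamma)\neq1$, then $\theta_i(w)\to0$ by Lemma~\ref{lem:state}(ii) and Claim~\ref{claim:cones}. If $\lambda(\gamma)=1$, then by hypothesis $\gamma$ is a product of conjugates of cells of $Z$ and their inverses. A lift of $\gamma$ is closed and killed by $r$ as soon as the corresponding lifts of these finitely many cells have survived. So $\theta_i(w)\geq1-O(\epsilon)$, with a constant that depends only on $Z$ and $w$. Therefore
\[
\limsup_i d_i^{-1}\tr P(A^\circ_iA_i^{\circ*})\leq\tr P(A^\circ A^{\circ*})+O(\epsilon).
\]
We combine these estimates with \eqref{eq:mono} and let $\epsilon\to0$.
\end{proof}

\section{Inequality of volumes}\label{sec:vol}

\subsection{Slabs}
Let $Z=\langle t,E\mid C\rangle$ be a finite presentation and let $\psi\colon\pi_1Z\to\Z$ satisfy $\psi(t)=1$. Reidemeister--Schreier rewriting gives a presentation $Z_\infty$ of $\ker\psi$. Its generators are $e_i=t^iet^{-i-\psi(e)}$ and its relators are $c_i$, for $e\in E$, $c\in C$ and $i\in\Z$. We call $i$ the \emph{index}. An occurrence $o$ of $e$ in $c$ becomes an occurrence of $e_{i+\psi(c_o)}$ in $c_i$. We give the link $o$ the weight $\psi(c_o)$.

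\begin{lem}\label{lem:slab}
Suppose that $\I(C,E)$ is divided into blocks and free generators as in a stack, except that each block is only required to have a perfect matching and a strong top face. Then there are a constant $\kappa$, a height function on the nodes of $Z_\infty$ that differs from the index by at most $\kappa$, and subpresentations $Z_{[a,b]}$ of $Z_\infty$ for $a\leq b$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $Z_{[a,b]}$ contains all nodes with index in $[a+\kappa,b-\kappa]$, and none with index outside $[a-\kappa,b+\kappa]$.
\item No relator contains a generator of greater height than its own. The presentation $Z_{[a,b]}$ is a stack. Each of its blocks lies in a copy of a top face at a single height, and the rest of that face has a perfect matching. Each of its free generators lies over a free generator of $Z$ or has index at most $a+\kappa$.
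\item If the bottom faces are nonsingular, then $H_2(Z_\infty,Z_{[a,b]};\Q)=0$.
\item Let $A=\partial C/\partial E$, and let $A_{[a,b]}$ be the Fox matrix of $Z_{[a,b]}$ evaluated in $\ker\psi$. Then $L(A_{[a,b]})\geq(b-a)L(A)-\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
Take the function $h$ of the top face on each block, and $h=0$ on the free generators. After adding large constants to later blocks, we have $h(e)+\psi(c_o)<h(c)$ for every link not inside a block. Give a node $x_i$ the height $h^+(x_i)=i+h(x)$. Then a relator contains only generators of the same or smaller height. The nodes of a given height span one copy of each top face, together with some free generators. The bottom faces give, in the same way, a function $h^-$ with the opposite inequalities. Let $Z_{[a,b]}$ consist of the nodes with $h^-\geq a$ and $h^+\leq b$. It is a subpresentation, and (i) is clear.

For (ii), fix a perfect matching of each top face. In each copy of a face, take the relators that belong to $Z_{[a,b]}$ and their partners. The components of the subgraph they span are strong. We use them as blocks, ordered by height. If a generator of $Z_{[a,b]}$ has a partner that is missing from $Z_{[a,b]}$, then that partner has $h^-<a$. So the generator has index at most $a+\kappa$.

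For (iii), consider a non-zero relative $2$-cycle. If it involves a relator with $h^+>b$, look at the largest such height. Only the relators of that height contribute to the generators of that height, which contradicts the nonsingularity of the top faces. Otherwise all of its relators have $h^-<a$. We then look at the smallest value of $h^-$ and use the bottom faces.

Part (iv) is an inequality of Szeg\H{o} type (cf.\ \cite{LT}). Let $A_n$ be the Fox matrix of the relators with index in an interval of $n$ integers. For $\delta>0$ put $f(n)=\log\det(A_nA_n^*+\delta I)$. By \eqref{eq:moments} and polynomial approximation, $f(n)/n\to\log\det(AA^*+\delta I)$. By Fischer's inequality $f$ is subadditive, so $f(n)/n$ is at least this limit. Letting $\delta\to0$ gives $L(A_n)\geq nL(A)$. For $n=b-a+O(1)$, the matrix $A_{[a,b]}$ is obtained from $A_n$ by deleting boundedly many rows of bounded norm. Fischer's inequality now gives (iv), after enlarging $\kappa$.
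\end{proof}

The lemma applies to a strong presentation, viewed as a single block. It also applies to any stack $Y$ with any homomorphism $\psi\colon\pi_1Y\to\Z$. For this we add a generator $s$ that occurs in no relator, put $\psi(s)=1$, and let $s$ play the role of $t$. We write $Y_{[a,b]}$ for the resulting slabs. In this second case all faces of all blocks are strong.

\subsection{Free subgroups of the target}
Let $K'$ be a strong knot, let $\phi'\colon G_{K'}\to\Z$ be an epimorphism, and put $U'=\ker\phi'$. Let $Z'=\langle t',E'\mid C'\rangle$ be a strong presentation for $\phi'$ with nonsingular bottom face.

\begin{prop}\label{prop:target}
Let $Y'=Z'_{[0,n]}$. The group $\pi_1Y'$ embeds in $U'$. Moreover, there is $\psi\colon\pi_1Y'\to\Z$ such that each $W'=Y'_{[a,b]}$ is a stack whose blocks have one link each. In particular $\pi_1W'$ is free on the free generators of $W'$, and it embeds in $G_{K'}*\langle s\rangle$.
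\end{prop}
\begin{proof}
Let $B$ be the copy of the top face at height $j$ in $Z'_\infty$, and let $Z'_{\leq j}$ be the subpresentation of the nodes of height at most $j$. For a perfect matching $M$ of $B$ put
\[
v(M)=\sum_{o\in M}[c_o]\in H_1(Z'_{\leq j};\Z).
\]
We first show that these classes are distinct. The argument is a group-theoretic form of an observation on sutured torsion in \cite{FJR}.

The group $\mathcal A=H_1(Z'_{\leq j},Z'_{\leq j-1};\Z)$ is the cokernel of the integer matrix of $B$. Since $B$ is strong, the order of $\mathcal A$ is the number of perfect matchings. Let $\chi$ be a non-trivial character of $\mathcal A$. It is trivial on the generators of height less than $j$. By the fundamental formula of Fox calculus, the Fox matrix of $B$ evaluated at $\chi$ kills the non-zero vector $(\chi(e)-1)_e$. Its determinant is $\pm\sum_M\chi(v(M))$, so this sum vanishes. By Fourier inversion, $M\mapsto v(M)$ induces a bijection onto $\mathcal A$.

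As in Lemma~\ref{lem:slab}(iii) we have $H_2(Z'_\infty,Z'_{\leq j};\Z)=0$. So the classes $v(M)$ remain distinct in $H_1(U';\Z)$. This group is torsion-free \cite{Crow}. Hence there is $\psi\colon U'\to\Q$ that separates the classes $v(M)$ at each of the finitely many heights occurring in $Y'$. We scale $\psi$ so that it is integral on $\pi_1Y'$.

The $\psi$-weight of $M$ is $\psi(v(M))$. By Lemma~\ref{lem:slab}(ii), each block of $Y'$ therefore has a unique perfect matching of maximal weight. Hence each block of $W'$ has a unique perfect matching. A bipartite graph with a unique perfect matching can be put in triangular order, so these blocks split into blocks with one link. Each relator of $W'$ then expresses its partner as a word in free generators and earlier generators. So $\pi_1W'$ is free as stated.

By Lemma~\ref{lem:slab}(iii) and Theorem~\ref{thm:Howie}, the free groups $\pi_1Y'_{[a,b]}$ embed in the kernel of $\psi$ on $\pi_1Y'*\langle s\rangle$. They exhaust this kernel, which is therefore locally free. It follows that $\pi_1Y'$ is locally indicable. Applying the same two results to $Y'\subseteq Z'_\infty$ shows that $\pi_1Y'$ embeds in $U'$.
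\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $K'$ is non-trivial: otherwise we need only $\det A\geq1$, which we check at the end of the proof. Write $\phi=\phi'\circ\mu$, take $Z'$ as above, and put $A'=\partial C'/\partial E'$. By Theorem~\ref{thm:LS} it suffices to prove that $L(A')\leq L(A)$.

\smallskip\noindent\emph{Step 1: matching the presentations.}
Let $t_0$ be the distinguished generator of the given presentation of $G$, and choose a word $w$ with $\mu(w)=t'$. For a large integer $p$, add a generator $t$ and the relator $t_0^{-p}wt_0^{p}t^{-1}$. Make $t$ the distinguished generator. After composing $\mu$ with an inner automorphism, we have $\mu(t)=t'$.

In the new relator, the last occurrence of $t_0$ has weight $0$ and all other occurrences of $t_0$ have negative weight. The occurrences of the other old generators have weight at most $|w|-p$. So for large $p$, a matching of maximal weight consists of that last occurrence and an old matching of maximal weight. Thus the new presentation is strong. The fundamental formula of Fox calculus shows that exchanging the omitted column multiplies the determinant by $\det(1-t)/\det(1-t_0)=1$. So $\det A$ is unchanged.

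Next add, for each $e'\in E'$, a generator that maps to $e'$, together with a defining relator in which it occurs once. This changes neither strongness nor $\det A$. Call the result $Z=\langle t,E\mid C\rangle$.

Choose $\ell\geq2$ bounding the valences of $\I(C,E)$, the lengths of the relators in $C'$, and the lengths of fixed words for the elements $\mu(e)$. Fix a real polynomial $P$ with $P\geq\log$ on $(0,\ell^2]$.

\smallskip\noindent\emph{Step 2: cutting twice.}
Let $n$ be large, and let $m$ be large compared with $n$. We write $O(1)$ for quantities bounded independently of $n$ and $m$, and $O_n(1)$ for quantities bounded independently of $m$. We write $\mathcal E$ for any quantity of size $O(m)+O_n(1)$.

Let $Y'=Z'_{[0,n]}$, take $\psi$ from Proposition~\ref{prop:target}, and let $W'=Y'_{[0,m]}$. Let $S$ be the set of free generators of $W'$, and let $T'$ be the set of its other generators. Thus $\pi_1W'=F(S)$.

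Since $\mu(t)=t'$, each $\mu(e_i)$ is a word of length at most $\ell$ in generators $e'_{i'}$ with $|i-i'|=O(1)$. So for some $a=O(1)$, the slab $Y=Z_{[a,n-a]}$ maps to $\pi_1Y'$. Pull $\psi$ back to $\pi_1Y$. In the same way, for some $b=O_n(1)$, the generators of $W=Y_{[b,m-b]}$ map to words of length at most $\ell$ in the generators of $W'$. As $\pi_1W'$ embeds in $G_{K'}*\langle s\rangle$, we obtain a homomorphism
\[
\nu\colon\pi_1W\to F(S).
\]
We also have the natural map $\lambda\colon\pi_1W\to G*\langle s\rangle$, whose target is locally indicable.

The nodes of $W$ and $W'$ have two indices and two heights, one from each cut. Let $X$ be the set of generators of the stack $W$, and let $X_0$ be the set of free ones. By Lemma~\ref{lem:slab}(ii), each element of $X_0$ has first index $O(1)$ or second index $O_n(1)$. In particular $|X_0|=\mathcal E$.

\smallskip\noindent\emph{Step 3: estimates in the target.}
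By the chain rule, the Fox matrix of $W'$ is $M_1\cdot(I,-J)$, where $J=\partial T'/\partial S$. Here $M_1$ is triangular, with group elements up to sign on the diagonal. So its $L$ equals $\Psi_S(T')$. Two applications of Lemma~\ref{lem:slab}(iv), together with the embeddings of Proposition~\ref{prop:target}, give
\[
\Psi_S(T')\geq nm\,L(A')-\mathcal E .
\]
By Step 1, all but $\mathcal E$ elements of $T'$ belong to $\nu X$. Add the missing ones to $\nu X$, one at a time in stack order. Each is a word of length at most $\ell$ in $S$ and in elements already present. By Lemma~\ref{lem:add},
\begin{equation}\label{eq:lower}
\Psi_S(\nu X)\geq nm\,L(A')-\mathcal E .
\end{equation}

Let $T'_0$ consist of the elements of $T'$ whose first height is at most a suitable $O(1)$, or whose second height is at most a suitable $O_n(1)$. Then $|T'_0|=\mathcal E$, and every element of $\nu X_0$ is a word of length at most $\ell$ in $S\cup T_0'$. By Lemma~\ref{lem:slab}(ii), neither height increases when we pass from an element of $T'$ to a letter of its defining relator. So every element of $T'_0$ is a word of length at most $\ell$ in $S$ and earlier elements of $T_0'$. Lemma~\ref{lem:add} gives
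\begin{equation}\label{eq:upper}
\Psi_S(\nu X_0)\leq\mathcal E .
\end{equation}

\smallskip\noindent\emph{Step 4: estimates in the source.}
A closed walk in the incidence graph of $W$ projects to a closed walk in $\I(C,E)$. The words they read are conjugate in $G*\langle s\rangle$. Consider the finitely many closed walks of length at most $2\deg P$ in $\I(C,E)$ that read the identity of $G$. For each of them, fix an expression of its word as a product of conjugates of relators and their inverses.

Rewrite these expressions twice. This shows that a lift of such a walk is closed and reads the identity of $\pi_1W$, provided that it starts far from the boundary. Here ``far'' means that its first index is at distance at least a suitable $O(1)$ from the ends of $[0,n]$, and its second index is at distance at least a suitable $O_n(1)$ from the ends of $[0,m]$.

Let $C^\circ$ be the set of relators of $W$ that are far from the boundary. It satisfies the hypothesis of Theorem~\ref{thm:compare} and omits only $\mathcal E$ relators. By \eqref{eq:moments},
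\[
\tr P(A^\circ A^{\circ*})=nm\tr P(AA^*)+\mathcal E .
\]
Theorem~\ref{thm:compare}, together with \eqref{eq:lower} and \eqref{eq:upper}, now yields
\[
nm\,L(A')\leq nm\tr P(AA^*)+\mathcal E .
\]
Divide by $nm$, let $m\to\infty$, and then let $n\to\infty$. We get $L(A')\leq\tr P(AA^*)$. Finally, let $P$ approximate $\log(x+\delta)$ from above and let $\delta\to0$. This gives $L(A')\leq L(A)$.

If $K'$ is trivial, apply Theorem~\ref{thm:compare} to the slabs $Z_{[0,n]}$, with $\nu$ trivial and $\lambda$ the natural map to $G$. The computation of Step 4 gives $0\leq n\tr P(AA^*)+O(1)$, and hence $L(A)\geq0$.
\end{proof}

\begin{prop}\label{prop:homog}
Homogeneous knots and fibered knots are strong.
\end{prop}
\begin{proof}
A fibered knot has, for either choice of $\phi$, a presentation with relators $tx_it^{-1}f(x_i)^{-1}$. Here $f$ is an automorphism of the free group on the $x_i$. There is a single term of highest degree. The terms of lowest degree add up to the determinant of $f$ on homology, up to sign, and this is non-zero.

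Now take a homogeneous diagram with $c$ crossings and $u$ Seifert circles. Use its Dehn presentation, in which the unbounded region is trivial and $t^{\pm1}$ is an adjacent region. The abelianized Fox matrix is Alexander's matrix, and the terms of its determinant are the Kauffman states \cite{Kau1}, \cite[Sections 3--5]{Kau2}.

A Kauffman state marks one corner at each crossing. A marker is a \emph{black hole} if it lies between the two incoming strands, and a \emph{white hole} if it lies between the two outgoing strands. Up to a common unit, a state contributes $(-1)^\beta\tau^\alpha$, where $\beta$ is the number of black holes. Each hole contributes $\pm\frac12$ to $\alpha$, and this sign changes with the colour of the hole and with the sign of the crossing. The other markers contribute $0$.

Smoothing each crossing according to its marker produces a single curve, and the holes are exactly the crossings smoothed as in Seifert's algorithm. So the remaining crossings connect the Seifert graph, and there are at most $c-u+1$ holes. Thus $|\alpha|\leq(c-u+1)/2$. Both extreme values occur, because the Alexander polynomial of a homogeneous diagram has breadth $c-u+1$ \cite{Crom}.

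In a state that attains a given extreme value, the crossings that are not holes form a spanning tree of the Seifert graph. The black holes are then exactly the crossings of one fixed sign outside this tree. By homogeneity, all spanning trees contain the same number of crossings of that sign. Hence $\beta$ is constant on these states. So the terms of highest degree have a common sign, and so do the terms of lowest degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $K'$, and hence $K$, is non-trivial. Both knots are strong by Proposition~\ref{prop:homog}, and $G_K$ is locally indicable. Apply Theorems~\ref{thm:general} and~\ref{thm:LS}.
\end{proof}

The same proof applies to any two strong knots, but it does not solve Problem~\ref{prob} in general. For example, a strong presentation of a knot with trivial Alexander polynomial whose lowest terms do not cancel has exactly one term. Its group is then cyclic, so no non-trivial knot with trivial Alexander polynomial is strong.

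In the source, the sign condition is used to ensure that all flat blocks are nonsingular. Without it, a relator such as $xux^{-1}v^{-1}$, with $u$ and $v$ in the kernel, can prevent a loop from being released. In the target, the condition provides the free subgroups of Proposition~\ref{prop:target}. We leave the following question.

\begin{q}
Does Theorem~\ref{thm:general} hold for every knot $K'$? Does it hold for every deficiency one presentation of a knot group $G$?
\end{q}

\end{document}
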